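\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\def\R{\mathbb{R}}
\def\e{\epsilon}
\def\p{\partial}
\def\cU{\mathcal{U}}
\def\cD{\mathcal{D}}
\def\cN{\mathcal{N}}
\newcommand{\av}[1]{\langle #1\rangle}
\newenvironment{proof}{\noindent{\it Proof.}}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf Rigorous justification of Whitham's modulation equations\\
for kink trains of the nonlinear Klein--Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Whitham's modulation equations govern slowly modulated kink trains of the nonlinear Klein--Gordon equation, for every smooth periodic potential and in every space dimension. The waves and their modulations may be large, and neither integrability nor analyticity is assumed. The error is controlled for as long as the solution of the modulation equations stays smooth and subluminal. For all other wave trains of this equation, apart from a finite-gap exception, the corresponding statement is false.
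\end{abstract}

\section{Introduction}

Periodic travelling waves of a conservative equation come in families, and the parameters of a wave train typically drift over many wavelengths. Whitham \cite{W65,W74} proposed that the local wave number and frequency then obey a first-order system, obtained by averaging over one period. Luke \cite{Luke} recovered this system from a two-scale expansion. Both derivations are formal. To justify them, one has to show that a modulation of size one on the length scale $1/\e$ is followed by true solutions for times of order $1/\e$.

For conservative equations, such proofs are known in special situations. Inverse scattering gives them for integrable equations, such as the Korteweg--de Vries equation \cite{LL,DVZ} and the one-dimensional sine--Gordon equation with special analytic data \cite{BM}. A second group of results concerns plane waves $re^{i(kx-\omega t)}$ of equations with a gauge symmetry, for which polar coordinates remove the fast phase. These include nonlinear Schr\"odinger equations and systems, in analytic or Gevrey classes \cite{DS,BKS} and in Sobolev spaces \cite{Gr,BKZ,CM}, and the complex cubic Klein--Gordon equation in Gevrey classes \cite{HLS}. Lebeau \cite{Leb} studied large oscillations of wave equations with a power nonlinearity in an analytic setting and showed that they are strongly unstable. For general Hamiltonian wave trains, the modulation equations are known to give the spectrum of the linearization near the origin \cite{BNR}. The nonlinear theory in \cite{DSSS,JNRZ} relies on dissipation. To our knowledge, the justification in finite regularity has remained open for conservative wave trains that are neither integrable nor generated by a gauge symmetry.

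We study this problem for the standard example of the theory \cite[Chapter 14]{W74}, the nonlinear Klein--Gordon equation
\begin{equation}\label{KG}
u_{tt}-\Delta u+V'(u)=0,\qquad x\in\R^n,\quad n\ge1.
\end{equation}
Here $V$ is any smooth $2\pi$-periodic function. A wave train is a non-constant solution $u=P(k\cdot x-\omega t)$ with periodic $P'$. It is {\em subluminal} if $\sigma=|k|^2-\omega^2>0$ and {\em superluminal} if $\sigma<0$. It is {\em rotational} if $P'$ has no zeros, and otherwise $P$ is periodic and the train is {\em librational}. Subluminal rotational trains are called {\em kink trains}. For the sine--Gordon equation they are the only spectrally stable wave trains \cite{Scott,JMMP13}; other periodic potentials are studied in \cite{JMMP14}.

For each $\sigma>0$, the profile $U(\theta;\sigma)$ of the kink train is defined by
\begin{equation}\label{profile}
\sigma U_{\theta\theta}=V'(U),\qquad U_\theta>0,\qquad U(\theta+2\pi;\sigma)=U(\theta;\sigma)+2\pi .
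\end{equation}
We fix the dependence of the origin of $\theta$ on $\sigma$ by requiring
\begin{equation}\label{normal}
\av{U_\theta U_\sigma}=0,
\end{equation}
where $\av{\cdot}$ is the mean over one period in $\theta$. In the slow variables $(\e t,\e x)$, again denoted by $(t,x)$, equation (\ref{KG}) becomes
\begin{equation}\label{KGe}
\e^2(u_{tt}-\Delta u)+V'(u)=0.
\end{equation}
Whitham's approximation is
\begin{equation}\label{ansatz}
u^W(t,x)=U\Big(\frac{\Theta(t,x)}{\e};\sigma(t,x)\Big),\qquad \sigma=|\nabla\Theta|^2-\Theta_t^2,
\end{equation}
where the phase $\Theta$ solves the Whitham equation
\begin{equation}\label{Wh}
\p_t\big(W(\sigma)\Theta_t\big)-\nabla\cdot\big(W(\sigma)\nabla\Theta\big)=0,\qquad W(\sigma)=\av{U_\theta^2}.
\end{equation}
With $\omega=-\Theta_t$ and $k=\nabla\Theta$, this is the usual system $k_t+\nabla\omega=0$, $(W\omega)_t+\nabla\cdot(Wk)=0$.

A direct energy estimate for $u-u^W$ gives the useless factor $e^{Ct/\e}$, because the coefficient $V''(u^W)$ changes sign and oscillates rapidly. Pelinovsky and Schneider \cite{PS} also faced estimates that degenerate in the laboratory frame, when they derived the short-pulse equation from a quasilinear Klein--Gordon equation. Their remedy was to pass to scaled variables travelling with the wave before introducing the error, and to use the slow derivative in that frame as an energy multiplier. In a similar spirit, we use a frame that follows each crest of the train. In this frame the slow derivative is the vector field
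\begin{equation}\label{X}
X=\p_t+c\cdot\nabla,\qquad c=-\frac{\Theta_t\nabla\Theta}{|\nabla\Theta|^2}.
\end{equation}
It annihilates the fast phase, and it is timelike exactly when $\sigma>0$. The second ingredient is to measure the error as a shift of the phase, which is possible because $U_\theta>0$. Together they cancel every term of order $1/\e$ in the energy balance, including the nonlinear ones.

Since (\ref{KGe}) has unit speed of propagation, we work in a truncated cone. Fix $R>T>0$ and put
$$
K=\{0\le t\le T,\ |x|\le R-t\},\qquad B_t=\{|x|<R-t\},
$$
$$
\|f\|_{t,\lambda}=\|f(t,\cdot)\|_{L^2(B_t)}+\lambda\|\p f(t,\cdot)\|_{L^2(B_t)},\qquad \p=(\p_t,\nabla).
$$
Given $\Theta$, any real function $u$ on $K$ has a unique {\em phase} $\Phi$, defined by
\begin{equation}\label{phase}
u(t,x)=U\Big(\frac{\Phi(t,x)}{\e};\sigma(t,x)\Big).
\end{equation}
Our first theorem says that the true wave number and frequency, given by $\p\Phi$, follow those predicted by Whitham.

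\begin{theorem}\label{th1}
Let $\Theta\in C^4(K)$ solve (\ref{Wh}) with $\sigma>0$ on $K$. There are $\e_0,C_0>0$ such that the following holds for $0<\e<\e_0$. For any initial data in $H^1(B_0)\times L^2(B_0)$, equation (\ref{KGe}) has a unique finite-energy solution on $K$, and its phase satisfies
\begin{equation}\label{main1}
\sup_{t\in[0,T]}\|\Phi-\Theta\|_{t,1}\le C_0\big(\|\Phi-\Theta\|_{0,1}+\e\big).
\end{equation}
\end{theorem}

Bound (\ref{main1}) locates the crests up to a distance comparable to one wavelength. The next theorem compares $u$ with $u^W$ directly.

\begin{theorem}\label{th2}
Assume in addition that $\Theta$ is smooth on $K$. There are $\e_0,C_0>0$ and $\gamma=\gamma(n)>0$ such that, for $0<\e<\e_0$ and $0\le\eta\le1$, every finite-energy solution of (\ref{KGe}) with $\|u-u^W\|_{0,\e}\le\e\eta$ satisfies
\begin{equation}\label{main2}
\sup_{t\in[0,T]}\|u-u^W\|_{t,\e}\le C_0(\eta+\e)^\gamma .
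\end{equation}
If $n=1$, then also $\sup_K|u-u^W|\le C_0(\eta+\e)^{\gamma/2}$.
\end{theorem}

The restriction to kink trains cannot be removed. After a Lorentz transformation, any other wave train of (\ref{KG}) is either a periodic function $P(x_1)$ or a function $P(t)$. Put $X=\p_t$ in the first case and $X=\p_{x_1}$ in the second, so that $X$ is again tangent to the crests. For kink trains, (\ref{main1}) implies that $\e Xu$ stays small. For the other trains this fails almost at once.

\begin{theorem}\label{th3}
Let $V$ be non-constant and let $P$ be as just described. If $P=P(t)$ is librational, assume that the spectrum of $\mathcal H=-\p_t^2-V''(P(t))$ on $L^2(\R)$ has a gap in $(0,\infty)$. Then there is $\delta>0$ with the following property. For every $N\in\mathbb N$ and all small $\e$, there is a smooth solution $u$ of (\ref{KGe}) whose initial data differ from those of $P(\cdot/\e)$ by $\mathcal O(\e^N)$ in $C^N$, and which satisfies
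$$
\|\e Xu(t_\e,\cdot)\|_{L^2(B_{t_\e})}\ge\delta\quad\mbox{at some time}\quad t_\e=\mathcal O(\e|\log\e|).
$$
\end{theorem}

\begin{remark}
Theorem \ref{th1} has no smallness assumption on $V$, $\Theta$, $T$, or the initial error. In the variables of (\ref{KG}), the estimate covers the time interval $[0,T/\e]$. It also yields Whitham's averaged densities and fluxes, see Corollary \ref{cor}.
\end{remark}

\begin{remark}
Theorem \ref{th2} applies with $\eta=0$ to the initial data of the bare ansatz (\ref{ansatz}). The factor $\e$ in its hypothesis is necessary. Indeed, two uniform trains with frequencies $\omega$ and $\omega+\e$ start at distance $\mathcal O(\e)$ and lose phase coherence at times of order one.
\end{remark}

\begin{remark}
The spectral hypothesis of Theorem \ref{th3} can fail only if $\mathcal H$ has at most two open gaps. We make no claim for these exceptional librational trains, for times after $\Theta$ loses regularity, or for equations of Korteweg--de Vries type. The mechanism behind Theorem \ref{th3} is known \cite{JMMP14,Leb}. We include the theorem to show the range of the new results, which are Theorems \ref{th1} and \ref{th2}.
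\end{remark}

\begin{remark}
Several ideas are borrowed. Writing a function through a monotone family of solutions is the classical method of fields of extremals; see \cite{Moser} for periodic elliptic problems. Our energy is a relative energy in the sense of \cite{Daf,Bre}. Jerrard \cite{Jer} used energy estimates in a moving frame to follow a single kink. That the first correction to the phase solves the linearized Whitham equation is known formally \cite{HB}, and the oscillating test functions of Section 6 come from homogenization \cite{BLP}.
\end{remark}

{\bf Organization of the paper:} Section 2 treats the profile, the Whitham equation, and a correction to the ansatz. Section 3 introduces the phase error of a finite-energy solution and derives its equation. The energy estimates are given in Section 4. Sections 5, 6, and 7 contain the proofs of Theorems \ref{th1}, \ref{th2}, and \ref{th3}.

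{\bf Notations:} Greek indices run from $0$ to $n$, with $x^0=t$. They are raised with $m={\rm diag}(1,-1,\dots,-1)$ and summed when repeated. We write $\Box=\p^\mu\p_\mu$ and $Q(f,g)=\p^\mu f\,\p_\mu g$, so that $\sigma=-Q(\Theta,\Theta)$. For a function $F(t,x,\theta)$, the symbol $F_{,\mu}$ denotes the derivative in $x^\mu$ at fixed $\theta$. Periodic means $2\pi$-periodic in $\theta$, except in Section 7. In Sections 2--6, constants $C$ depend on $V$, $K$, and $\Theta$, but not on $\e$ or $u$.

\section{Wave trains and local solutions of the Whitham equation}

Let $L=-\sigma\p_\theta^2+V''(U)$. Differentiating (\ref{profile}) in $\theta$ and in $\sigma$ gives $LU_\theta=0$ and $LU_\sigma=U_{\theta\theta}$. The first relation implies
\begin{equation}\label{factor}
U_\theta L(U_\theta h)=-\sigma(U_\theta^2h_\theta)_\theta .
\end{equation}
Two integrations of (\ref{factor}) show that, for periodic $F$ with $\av{U_\theta F}=0$, the equation $L(U_\theta h)=F$ has a unique periodic solution with $\av h=0$. This solution depends on parameters as smoothly as $F$ and $U$ do.

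\begin{lemma}\label{lem-profile}
There is a smooth function $U$ on $\R\times(0,\infty)$ satisfying (\ref{profile}) and (\ref{normal}). Moreover,
\begin{equation}\label{Wstar}
W+2\sigma W'=W_*,\qquad\mbox{where}\quad W_*:=\av{U_\theta^{-2}}^{-1}\le W.
\end{equation}
\end{lemma}

\begin{proof}
Increasing solutions satisfy $\sigma U_\theta^2=2V(U)+2e$ with a constant $e>-\min V$. The last condition in (\ref{profile}) reads
$$
\frac1{2\pi}\int_0^{2\pi}\frac{du}{\sqrt{2V(u)+2e}}=\frac1{\sqrt\sigma}.
$$
The left side has negative derivative in $e$ and tends to zero as $e\to\infty$. It diverges as $e\downarrow-\min V$, since $V-\min V$ vanishes at least quadratically at a minimum. Hence $e$ is a smooth function of $\sigma>0$, and so is the solution with $U(0;\sigma)=0$. Replacing $\theta$ by $\theta+\beta(\sigma)$ adds $\beta'W$ to $\av{U_\theta U_\sigma}$, so (\ref{normal}) can be arranged.

Write $U_\sigma=U_\theta q$ with periodic $q$. By (\ref{factor}) and $LU_\sigma=U_{\theta\theta}$, the function $2\sigma U_\theta^2q_\theta+U_\theta^2$ does not depend on $\theta$. It equals $W_*$ because $\av{q_\theta}=0$. Therefore
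$$
W'=2\av{U_\theta(U_\theta q)_\theta}=\av{U_\theta^2q_\theta}=\frac{W_*-W}{2\sigma}.
$$
The bound $W_*\le W$ is the Cauchy--Schwarz inequality.
\end{proof}

By (\ref{Wstar}), equation (\ref{Wh}) can be written as $G^{\mu\nu}\p_\mu\p_\nu\Theta=0$, where
\begin{equation}\label{G}
G^{\mu\nu}=Wm^{\mu\nu}+\frac{W-W_*}{\sigma}\,\p^\mu\Theta\,\p^\nu\Theta .
\end{equation}
In a Lorentz frame in which $\p\Theta=(0,\sqrt\sigma,0,\dots,0)$, we have $G={\rm diag}(W,-W_*,-W,\dots,-W)$. Thus $G$ is Lorentzian. Since $G\ge Wm$ as quadratic forms, the slices $t={\rm const}$ are spacelike for $G$, and its propagation speeds are at most one. The standard theory of second-order hyperbolic equations then gives the following statement.

\begin{proposition}\cite[Chapter 6]{Hor}\label{prop-Wh}
(a) Let $j>\frac n2+3$. For data $(\Theta,\Theta_t)(0,\cdot)\in H^{j+1}(B_0)\times H^j(B_0)$ with $\sigma>0$ on $\overline{B_0}$, there are $T>0$ and a solution $\Theta\in C^4(K)$ of (\ref{Wh}) with $\sigma>0$. It is smooth if the data are smooth.

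(b) Let $\Theta$ be a smooth solution on $K$ with $\sigma>0$, let $t_1\in(0,T]$, and let $\psi\in C_c^\infty(B_{t_1})$. The problem
\begin{equation}\label{dual}
\p_\mu(G^{\mu\nu}\p_\nu\chi)=0,\qquad \chi(t_1,\cdot)=0,\qquad (G^{00}\chi_t)(t_1,\cdot)=\psi
\end{equation}
has a smooth solution on $K\cap\{t\le t_1\}$ that vanishes near the lateral boundary. It satisfies $\|\chi\|_{C^3}\le C\|\psi\|_{C^{j_0}}$, where $j_0$ depends only on $n$ and $C$ does not depend on $t_1$.
\end{proposition}

From now on $\Theta$ is as in Theorem \ref{th1}, and $U$ stands for $U(\theta;\sigma(t,x))$. Put $\cD F=2\p^\mu\Theta\,F_{,\mu}+(\Box\Theta)F$.

\begin{lemma}\label{lem-corr}
There is a periodic function $h(t,x,\theta)$, which is $C^2$ together with all its $\theta$-derivatives, such that $\cU(t,x,\theta)=U(\theta+\e h(t,x,\theta);\sigma)$ satisfies
\begin{equation}\label{res}
-\sigma\cU_{\theta\theta}+V'(\cU)+\e\cD\cU_\theta+\e^2m^{\mu\nu}\cU_{,\mu\nu}=\e^2r,
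\end{equation}
with $r$ periodic and bounded uniformly for small $\e$. If $\Theta$ is smooth, then all derivatives of $r$ are uniformly bounded, and
\begin{equation}\label{means}
\av{U_\theta^2h_\theta}=0,\qquad \av{\cU_\theta r}=\mathcal O(\e).
\end{equation}
\end{lemma}

\begin{proof}
We have $\cU=U+\e U_1+\mathcal O(\e^2)$ with $U_1=U_\theta h$. The terms of order one in (\ref{res}) cancel by (\ref{profile}). The terms of order $\e$ cancel if $LU_1=-\cD U_\theta$. This equation is solvable, because
$$
\av{U_\theta\cD U_\theta}=\p^\mu(W\p_\mu\Theta)=0
$$
by (\ref{Wh}). Its right side contains at most two derivatives of $\Theta$, which gives the regularity of $h$. The bounds on $r$ follow from Taylor's formula in $\e$.

Next, the symmetry of $L$ and (\ref{normal}) give
\begin{align*}
\tfrac12\av{U_\theta^2h_\theta}&=\av{U_\theta\p_\theta U_1}=-\av{U_1LU_\sigma}=\av{U_\sigma\cD U_\theta}\\
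&=2Q(\Theta,\sigma)\av{U_\sigma U_{\sigma\theta}}+\Box\Theta\,\av{U_\sigma U_\theta}=0.
\end{align*}
Multiplying (\ref{res}) by $\cU_\theta$ and averaging, we obtain
$$
\av{\cU_\theta r}=\e^{-1}\p^\mu\big(\av{\cU_\theta^2}\p_\mu\Theta\big)+\p^\mu\av{\cU_\theta\cU_{,\mu}}.
$$
By the preceding computation and (\ref{normal}), we have $\av{\cU_\theta^2}=W+\mathcal O(\e^2)$ and $\av{\cU_\theta\cU_{,\mu}}=\mathcal O(\e)$ in $C^1$. Equation (\ref{Wh}) now gives the second relation in (\ref{means}).
\end{proof}

We take $\e_0$ so small that $1+\e h_\theta\ge\frac12$. Then $C^{-1}\le\cU_\theta\le C$, and $\cU(t,x,\cdot)$ is a diffeomorphism of $\R$.

\section{Finite-energy solutions of the Klein--Gordon equation}

We call $u$ a finite-energy function if it lies in the closure of $C^\infty(K)$ under the norm $\sup_t\|\cdot\|_{t,1}$.

\begin{lemma}\label{lem-KG}
For every $\e>0$ and all data in $H^1(B_0)\times L^2(B_0)$, equation (\ref{KGe}) has a unique finite-energy solution $u$ on $K$. It is the limit, in the above norm, of smooth functions $u_j$ such that $\e^2\Box u_j+V'(u_j)\to0$ in $L^2(K)$.
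\end{lemma}

\begin{proof}
The function $V'$ is globally Lipschitz. Picard iteration and the energy inequality for $\Box$ on $K$ therefore give existence and uniqueness on all of $K$. Choose smooth $F_j\to V'(u)$ in $L^2(K)$, and let $u_j$ solve $\e^2\Box u_j=-F_j$ with smooth data converging to those of $u$. Then $u_j\to u$ by the energy inequality, and $V'(u_j)-F_j\to0$ in $L^2(K)$.
\end{proof}

We define the phase error $\phi$ of a function $u$ by
\begin{equation}\label{phi}
u=\cU\Big(t,x,\frac{\Theta+\phi}{\e}\Big).
\end{equation}
For $F=F(t,x,\theta)$, we write $[F]$ for its value at $\theta=(\Theta+\phi)/\e$. The chain rule reads
\begin{equation}\label{chain}
\p_\mu[F]=[F_{,\mu}]+\e^{-1}[F_\theta]\,\p_\mu(\Theta+\phi).
\end{equation}
We put $A=[\cU_\theta]$, so that $C^{-1}\le A\le C$ regardless of the size of $\phi$.

\begin{lemma}\label{lem-error}
If $u\in C^2(K)$ and $\e^2\Box u+V'(u)=f$, then
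\begin{equation}\label{error}
\p^\mu(A^2\p_\mu\phi)=\e^{-1}A[\cU_{\theta\theta}]\,Q(\phi,\phi)+F_0,\qquad F_0=A\big(\e^{-1}f-\e[r]\big).
\end{equation}
\end{lemma}

\begin{proof}
Applying (\ref{chain}) twice to $u=[\cU]$ and using (\ref{res}), we find
$$
f=\e^2[r]+\e A\Box\phi+2\e[\cU_{\theta,\mu}]\p^\mu\phi+[\cU_{\theta\theta}]\big(2Q(\Theta,\phi)+Q(\phi,\phi)\big).
$$
By (\ref{chain}) again,
$$
2\e Q(A,\phi)=2\e[\cU_{\theta,\mu}]\p^\mu\phi+2[\cU_{\theta\theta}]\big(Q(\Theta,\phi)+Q(\phi,\phi)\big).
$$
Hence $f=\e^2[r]+\e A\Box\phi+2\e Q(A,\phi)-[\cU_{\theta\theta}]Q(\phi,\phi)$. Multiplication by $A/\e$ gives (\ref{error}).
\end{proof}

\begin{remark}\label{rem-density}
The integral relations below are at most quadratic in $\p\phi$, and their coefficients are bounded continuous functions of $(t,x,u)$. The inverse of $\cU(t,x,\cdot)$ has bounded continuous derivatives. For fixed $\e$, dominated convergence therefore allows us to pass to the limit along the sequence $u_j$ of Lemma \ref{lem-KG}. So we may compute with finite-energy solutions of (\ref{KGe}) as if they were $C^2$ and $f=0$.
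\end{remark}

\section{Energy estimates for the phase error}

Equation (\ref{error}) contains a quadratic term of size $1/\e$, and the derivatives of $A$ are also of size $1/\e$. To compare these two contributions, we introduce
$$
S_{\mu\nu}=A^2\Big(\p_\mu\phi\,\p_\nu\phi-\frac12m_{\mu\nu}Q(\phi,\phi)\Big).
$$

\begin{lemma}\label{lem-balance}
In the setting of Lemma \ref{lem-error}, every $C^1$ vector field $Z=Z^\nu\p_\nu$ on $K$ satisfies
\begin{equation}\label{balance}
\p^\mu(S_{\mu\nu}Z^\nu)=-\e^{-1}A[\cU_{\theta\theta}]\,Q(\phi,\phi)\,Z\Theta+F_0\,Z\phi+\mathcal R,
\end{equation}
where $|\mathcal R|\le C\|Z\|_{C^1}|\p\phi|^2$.
\end{lemma}

\begin{proof}
Differentiation gives
$$
\p^\mu S_{\mu\nu}=\p^\mu(A^2\p_\mu\phi)\,\p_\nu\phi-A\,\p_\nu A\;Q(\phi,\phi).
$$
We insert (\ref{error}) and
$$
\p_\nu A=[\cU_{\theta,\nu}]+\e^{-1}[\cU_{\theta\theta}](\p_\nu\Theta+\p_\nu\phi).
$$
The two cubic terms $\pm\e^{-1}A[\cU_{\theta\theta}]Q(\phi,\phi)\p_\nu\phi$ cancel. This leaves (\ref{balance}) with
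$$
\mathcal R=S_{\mu\nu}\p^\mu Z^\nu-A[\cU_{\theta,\nu}]Z^\nu Q(\phi,\phi),
$$
which obeys the stated bound.
\end{proof}

The remaining singular term in (\ref{balance}) vanishes when $Z$ is the derivative along the crests. This gives the main estimate of the paper.

\begin{lemma}\label{lem-energy}
The phase error of every finite-energy solution of (\ref{KGe}) satisfies
\begin{equation}\label{energy-bound}
\sup_{t\in[0,T]}\|\phi\|_{t,1}\le C\big(\|\phi\|_{0,1}+\e\|r\|_{L^\infty}\big).
\end{equation}
\end{lemma}

\begin{proof}
Take $Z=X$ from (\ref{X}). Then $X\Theta=0$. Since $\sigma>0$ on the compact set $K$, we have $\max_K|c|<1$. Hence the energy
$$
E(t)=\int_{B_t}S_{0\nu}X^\nu dx=\int_{B_t}A^2\Big(\frac12\phi_t^2+\frac12|\nabla\phi|^2+\phi_t\,c\cdot\nabla\phi\Big)dx
$$
is equivalent to $\|\p\phi(t,\cdot)\|_{L^2(B_t)}^2$, uniformly in $\e$ and $\phi$. The divergence theorem gives
$$
\frac{dE}{dt}=\int_{B_t}\p^\mu(S_{\mu\nu}X^\nu)\,dx-\int_{\p B_t}S_{\mu\nu}\,l^\mu X^\nu,\qquad l=\Big(1,-\frac{x}{|x|}\Big).
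$$
The tensor $S$ is a positive multiple of the usual energy-momentum tensor of the wave equation, and $l$ and $X$ are future-directed causal vectors. Therefore $S_{\mu\nu}l^\mu X^\nu\ge0$. By (\ref{balance}) and Remark \ref{rem-density},
$$
E(t)\le E(0)+C\int_0^t\big(E+\e\|r\|_{L^\infty}E^{1/2}\big)dt'.
$$
Gronwall's inequality bounds $\p\phi$. The bound on $\phi$ follows by integration in $t$, since the balls $B_t$ shrink.
\end{proof}

\begin{remark}
If $\Theta$ is affine, then $h=r=0$, the field $X$ is constant, and $\mathcal R=0$. So $E$ is non-increasing, and the bound on $\p\phi$ for a uniform kink train does not depend on $T$ or $R$.
\end{remark}

\section{Averaging arguments and the proof of Theorem \ref{th1}}

Existence and uniqueness are given by Lemma \ref{lem-KG}. Comparing (\ref{phase}) with (\ref{phi}), we see that $\Phi=\Theta+\phi+\e^2[h]$. By (\ref{chain}),
$$
\p_\mu(\Phi-\Theta)=(1+\e[h_\theta])\,\p_\mu\phi+\e[h_\theta]\,\p_\mu\Theta+\e^2[h_{,\mu}].
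$$
It follows that
$$
\|\Phi-\Theta\|_{t,1}\le C(\|\phi\|_{t,1}+\e),\qquad \|\phi\|_{0,1}\le C(\|\Phi-\Theta\|_{0,1}+\e).
$$
Together with (\ref{energy-bound}), these bounds yield (\ref{main1}) and prove Theorem \ref{th1}.

\medskip

To compute averages we use the spatial vector field $Y=|\nabla\Theta|^{-2}\nabla\Theta\cdot\nabla$, for which $Y\Theta=1$.

\begin{lemma}\label{lem-average}
Fix $t\in[0,T]$. Let $H(x,\theta)$ be a periodic $C^1$ function with $\av H=0$ and with compact support in $x\in B_t$. For every $\Psi\in H^1(B_t)$,
$$
\Big|\int_{B_t}H\Big(x,\frac\Psi\e\Big)dx\Big|\le C\|H\|_{C^1}\big(\e+\|\nabla(\Psi-\Theta)\|_{L^2(B_t)}\big).
$$
\end{lemma}

\begin{proof}
The function $\tilde H=\int_0^\theta H\,d\theta'$ is periodic, and
$$
\e\,{\rm div}\big(\tilde H(x,\Psi/\e)\,Y\big)=H(x,\Psi/\e)\big(1+Y(\Psi-\Theta)\big)+\mathcal O(\e\|H\|_{C^1}).
$$
The left side has zero integral over $B_t$.
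\end{proof}

\begin{corollary}\label{cor}
In Theorem \ref{th1}, suppose that $\eta:=\|\Phi-\Theta\|_{0,1}\le1$. Let $g(u,p)$ be a $C^1$ function on $\R\times\R^{1+n}$ that is $2\pi$-periodic in $u$ and satisfies $|\nabla_pg|\le C(1+|p|)$. Then, for $t\in[0,T]$ and $\psi\in C_c^1(B_t)$,
$$
\Big|\int_{B_t}\psi\,\Big(g(u,\e\p u)-\av{g(U,U_\theta\p\Theta)}\Big)dx\Big|\le C_g\|\psi\|_{C^1}(\eta+\e).
$$
In particular, the densities and fluxes of energy and momentum converge weakly to Whitham's averages as $\eta,\e\to0$.
\end{corollary}

\begin{proof}
By (\ref{phase}) and (\ref{main1}),
$$
\e\p u=U_\theta(\Phi/\e;\sigma)\,\p\Theta+\mathcal O(\eta+\e)\quad\mbox{in } L^2(B_t).
$$
We may thus replace $g(u,\e\p u)$ by the value of $g(U,U_\theta\p\Theta)$ at $\theta=\Phi/\e$, with an error $\mathcal O(\eta+\e)$ in $L^1$. Now apply Lemma \ref{lem-average} with $\Psi=\Phi$.
\end{proof}

\section{Duality arguments and the proof of Theorem \ref{th2}}

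Let $\Theta$ be smooth and put $s=\phi/\e$, so that $[F]=F(t,x,\Theta/\e+s)$. We first bound $s$ in the energy norm, and then show that it is small in a weak norm.

{\em Step 1: the initial data.} The function $s^W$ associated with $u^W$ solves $s^W+\e h(t,x,\Theta/\e+s^W)=0$. Hence, uniformly on $K$,
$$
s^W=\mathcal O(\e),\qquad \p s^W=-h_\theta(t,x,\Theta/\e)\,\p\Theta+\mathcal O(\e).
$$
The inverse of $\cU(t,x,\cdot)$ has bounded first and second derivatives, and $|\p u^W|\le C/\e$. Therefore
$$
|s-s^W|\le C|u-u^W|,\qquad |\p(s-s^W)|\le C\big(|\p(u-u^W)|+\e^{-1}|u-u^W|\big).
$$
At $t=0$, the hypothesis of Theorem \ref{th2} now gives
\begin{equation}\label{s0}
\|s\|_{L^2(B_0)}\le C\e,\qquad \|\p s+h_\theta(0,x,\Theta/\e)\,\p\Theta\|_{L^2(B_0)}\le C(\eta+\e).
\end{equation}
By Lemma \ref{lem-energy},
\begin{equation}\label{sbound}
\sup_{t\in[0,T]}\|s\|_{t,1}\le C.
\end{equation}
Consequently, Lemma \ref{lem-average} with $\Psi=\Theta+\e s$ shows that
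\begin{equation}\label{osc}
\Big|\int_{B_t}[H]\,dx\Big|\le C\e\|H\|_{C^1}
\end{equation}
for every $H$ as in that lemma.

{\em Step 2: the test function.} Fix $t_1\in(0,T]$ and $\psi\in C_c^\infty(B_{t_1})$ with $\|\psi\|_{C^{j_0}}\le1$. Let $\chi$ solve (\ref{dual}), so that $\|\chi\|_{C^3}\le C$. Below, $\iint$ denotes the integral over $K\cap\{t\le t_1\}$. Let $\chi_1(t,x,\theta)$ be the periodic function with zero mean such that
$$
\p_\theta\chi_1=\sigma^{-1}Q(\Theta,\chi)\big(1-W_*U_\theta^{-2}\big).
$$
It exists by the definition of $W_*$. By (\ref{G}),
\begin{equation}\label{J}
U_\theta^2\big(\p^\mu\chi+\p_\theta\chi_1\,\p^\mu\Theta\big)=G^{\mu\nu}\p_\nu\chi+(U_\theta^2-W)\,\Pi^\mu,
\end{equation}
where
$$
\Pi^\mu=\p^\mu\chi+\sigma^{-1}Q(\Theta,\chi)\,\p^\mu\Theta,\qquad \Pi^\mu\p_\mu\Theta=0.
$$
Equation (\ref{error}) takes the form
$$
\p^\mu(A^2\p_\mu s)=\cN-[\cU_\theta r],\qquad \cN=A[\cU_{\theta\theta}]\,Q(s,s).
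$$
We test it with $\chi^\e=\chi+\e[\chi_1]$, which vanishes near the lateral boundary, and obtain
\begin{equation}\label{weak}
\int_{B_t}A^2s_t\chi^\e dx\,\Big|_{t=0}^{t=t_1}=\iint A^2Q(s,\chi^\e)+\iint\cN\chi^\e-\iint[\cU_\theta r]\chi^\e .
\end{equation}

{\em Step 3: the terms of (\ref{weak}).} The last term is $\mathcal O(\e)$ by (\ref{means}) and (\ref{osc}).

The function $\cN$ is bounded in $L^1$ by (\ref{sbound}), so $\iint\cN\,\e[\chi_1]=\mathcal O(\e)$. To estimate $\iint\cN\chi$, we use (\ref{balance}) a second time, now with $Z=\chi Y$. Its singular term equals $-\e\cN\chi$. The functions $F_0Z\phi$ and $\mathcal R$ are $\mathcal O(\e^2)$ in $L^1$, and so are the boundary terms at $t=0$ and $t=t_1$. Integration of (\ref{balance}) therefore gives $\iint\cN\chi=\mathcal O(\e)$.

For the first term on the right of (\ref{weak}), we have $A^2=[U_\theta^2]+\mathcal O(\e)$ and
$$
\p^\mu\chi^\e=\p^\mu\chi+[\p_\theta\chi_1]\,\p^\mu\Theta+\mathcal O\big(\e(1+|\p s|)\big).
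$$
By (\ref{sbound}) and (\ref{J}),
\begin{equation}\label{split}
\iint A^2Q(s,\chi^\e)=\iint G^{\mu\nu}\p_\nu\chi\,\p_\mu s+\iint[U_\theta^2-W]\,\Pi^\mu\p_\mu s+\mathcal O(\e).
\end{equation}
By (\ref{dual}) and (\ref{s0}), the first integral on the right equals $\int_{B_{t_1}}s\psi\,dx+\mathcal O(\e)$. Let $M(t,x,\theta)$ be the primitive of $U_\theta^2-W$ in $\theta$ with zero mean. Since $\Pi^\mu\p_\mu\Theta=0$, the chain rule (\ref{chain}) gives
$$
[U_\theta^2-W]\,\Pi^\mu\p_\mu s=\p_\mu[M\Pi^\mu]-[(M\Pi^\mu)_{,\mu}].
$$
Both $M\Pi^0$ and $(M\Pi^\mu)_{,\mu}$ have zero mean and are bounded in $C^1$. So the second integral on the right of (\ref{split}) is $\mathcal O(\e)$ by (\ref{osc}).

Finally, consider the left side of (\ref{weak}). The contribution of $t=t_1$ is $\mathcal O(\e)$, because $\chi(t_1,\cdot)=0$. At $t=0$, we have $A^2=U_\theta^2(\Theta/\e;\sigma)+\mathcal O(\e+|s|)$, and (\ref{s0}) gives
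$$
\int_{B_0}A^2s_t\chi^\e dx=-\int_{B_0}(U_\theta^2h_\theta)\big|_{\theta=\Theta/\e}\,\Theta_t\,\chi\,dx+\mathcal O(\eta+\e).
$$
The remaining integral is $\mathcal O(\e)$ by (\ref{means}) and Lemma \ref{lem-average} with $\Psi=\Theta$. Collecting the terms, we have shown that
\begin{equation}\label{weaknorm}
\Big|\int_{B_{t_1}}s\psi\,dx\Big|\le C(\eta+\e)\|\psi\|_{C^{j_0}}\qquad\mbox{for all }\psi\in C_c^\infty(B_{t_1}).
\end{equation}

{\em Step 4: interpolation.} For small $d>0$, set $s(t_1,\cdot)$ equal to zero for $|x|>R-t_1-2d$ and mollify the result at scale $d$. This gives $\psi\in C_c^\infty(B_{t_1})$ with
$$
\|s-\psi\|_{L^2}\le Cd^{1/2}\|s\|_{H^1},\qquad \|\psi\|_{C^{j_0}}\le Cd^{-j_0-n/2}\|s\|_{L^2},
$$
where all norms are taken over $B_{t_1}$. Write $\|s\|_{L^2}^2=\int s\psi+\int s(s-\psi)$. By (\ref{sbound}) and (\ref{weaknorm}),
$$
\|s\|_{L^2}\le C\big((\eta+\e)d^{-j_0-n/2}+d^{1/2}\big).
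$$
Optimizing in $d$ gives $\|s\|_{L^2}\le C(\eta+\e)^\gamma$ with $\gamma=1/(2j_0+n+1)$. By (\ref{phi}) and (\ref{chain}),
$$
|u-u^W|\le C(|s|+\e),\qquad \e|\p(u-u^W)|\le C(|s|+\e+\e|\p s|),
$$
and (\ref{main2}) follows. For $n=1$ we also use $\|s\|_{L^\infty}^2\le C\|s\|_{L^2}\|s\|_{H^1}$. This proves Theorem \ref{th2}.

\begin{remark}
For prepared data the rate is $\mathcal O(\e)$. By (\ref{means}), the limit $r_0$ of $r$ as $\e\to0$ satisfies $\av{U_\theta r_0}=0$, so $L(U_\theta h_2)=-r_0$ has a periodic solution. Replacing $h$ by $h+\e h_2$ makes $r=\mathcal O(\e)$. Take the initial data for which the corresponding $\phi$ and $\phi_t$ vanish. Lemma \ref{lem-energy} then gives $\|s\|_{t,1}\le C\e$, and hence $\|u-u^W\|_{t,\e}\le C\e$ on $[0,T]$.
\end{remark}

\section{Unstable wave trains and the proof of Theorem \ref{th3}}

We need the following classical facts on Hill's equation.

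\begin{proposition}\cite{Borg,MW}\label{prop-Hill}
Let $q$ be smooth, real, and $\ell$-periodic, and let $\mathcal H=-\p_t^2+q$ on $L^2(\R)$. An $\ell$-periodic solution of $\mathcal Hv=Ev$ has no zeros only if $E$ is the bottom of the spectrum. It has two zeros per period only if $E$ is an endpoint of the second gap, which may be closed. In an open gap, the Floquet multipliers are real and one of them has modulus greater than one. If all gaps are closed, then $q$ is constant.
\end{proposition}

Suppose that $P=P(t)$, so that $\mathcal HP'=0$. If $P$ is rotational, then $0$ is the bottom of the spectrum. The function $V''(P)$ is not constant, so there is a gap in $(0,\infty)$. If $P$ is librational, such a gap exists by hypothesis. In this case $P'$ has two zeros per period, so the hypothesis holds whenever some gap beyond the second is open, as stated in the Introduction.

It suffices to consider solutions of (\ref{KG}) that depend on $t$ and $x=x_1$ and are periodic in $x$. For $u=P+v$, we have
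\begin{equation}\label{pert}
v_{tt}-v_{xx}+V''(P)v=\mathcal O(v^2).
\end{equation}
Let $\|v(t)\|$ be the norm of $(v,v_t)$ in $H^1\times L^2$ over one spatial period. We claim that, for a suitable period and some $\lambda>0$, the linear part of (\ref{pert}) has two properties.
\begin{itemize}
\item[(i)] Its propagator from time $t'$ to time $t\ge t'$ has norm at most $Ce^{3\lambda(t-t')/2}$.
\item[(ii)] It has a smooth real solution $v_*$ with $\|v_*(t)\|\le Ce^{\lambda t}$, and with $\|Xv_*(t_i)\|_{L^2}\ge c_1e^{\lambda t_i}$ along an arithmetic progression $t_i\to\infty$, where $c_1>0$.
\end{itemize}

If $P=P(x)$, we use the period of $P$. The operator $-\p_x^2+V''(P)$ annihilates $P'$, which changes sign. Hence its lowest eigenvalue $-\lambda^2$ is negative. If $\varphi$ is the corresponding eigenfunction, then (ii) holds with $v_*=e^{\lambda t}\varphi(x)$. Property (i) follows from the spectral theorem.

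If $P=P(t)$, choose $\kappa>0$ with $\kappa^2$ in an open gap of $\mathcal H$, and use the spatial period $2\pi/\kappa$. The $j$-th Fourier mode solves $\mathcal Hv=j^2\kappa^2v$. By Duhamel's formula, the propagator over one period $\ell$ of $P'$ is a compact perturbation of the unitary propagator of $v_{tt}-v_{xx}+v=0$. Its spectral radius $e^{\lambda\ell}$ exceeds one, because of the mode $j=1$. It is therefore attained at an eigenvalue, which is a real Floquet multiplier of some mode $j$. Here $j\ne0$, since $\mathcal HP'=0$ forces both multipliers of the zero mode to equal one. The spectral radius formula gives (i). Property (ii) holds with $v_*=e^{\lambda t}p(t)\cos(j\kappa x)$, where $p\not\equiv0$ is $2\ell$-periodic.

Now let $v$ solve (\ref{pert}) with the initial data of $\alpha v_*$, where $\alpha>0$ is small. We use $\|v^2\|_{L^2}\le C\|v\|_{H^1}^2$, Duhamel's formula, and (i). A continuity argument gives constants $C_1,\delta_0>0$, independent of $\alpha$, such that
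$$
\|v(t)-\alpha v_*(t)\|\le C_1\alpha^2e^{2\lambda t}\qquad\mbox{as long as}\quad \alpha e^{\lambda t}\le\delta_0 .
$$
Let $t_i$ be the last term of the progression with $\alpha e^{\lambda t_i}\le\min(\delta_0,c_1/(2C_1))$. Then $t_i=\mathcal O(|\log\alpha|)$, and $\alpha e^{\lambda t_i}$ is bounded below independently of $\alpha$. Since $XP=0$,
$$
\|Xu(t_i)\|_{L^2}\ge\tfrac12c_1\alpha e^{\lambda t_i}\ge\delta_1>0 .
$$

Take $\alpha=\e^{2N+1}$ and $t_\e=\e t_i$, and pass to the solution $u(t/\e,x/\e)$ of (\ref{KGe}). Its initial data are within $\mathcal O(\e^N)$ of those of $P(\cdot/\e)$ in $C^N$. The function $\e Xu(t_\e,\cdot)$ has a period of order $\e$ in $x_1$, so its norm in $L^2(B_{t_\e})$ is comparable to its root mean square. The latter is bounded below independently of $\e$ and $N$. This proves Theorem \ref{th3}.

\end{document}
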